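\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\by{\mathbf{y}}
\def\bz{\mathbf{z}}
\def\bw{\mathbf{w}}
\def\bY{\mathbf{Y}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Classification of Oscillating Solutions for Emden--Fowler Equations and the Fuller Problem of Arbitrary Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the solutions of $y^{(n)}=\pm|y|^k\sgn y$, where $n\ge3$, $k\ge0$, $k\neq1$, that change sign infinitely often while they blow up ($k>1$) or die out ($k<1$) in finite time. Each of them is shown to be asymptotic to a self-similar solution, and there is exactly one family of self-similar solutions for each admissible number of sign changes in $y,y',\dots,y^{(n)}$. The case $k=0$ determines the structure of the optimal synthesis in the Fuller problem of any order $m$. Modulo scaling it has exactly $\lfloor m/2\rfloor$ cycles, and every optimal trajectory converges to one of them, apart from a curve of initial states, present for odd $m$, from which there is no switching. The proofs combine a rescaling to a monotone cyclic system with a comparison between a solution and the rescaled copies of another.
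\end{abstract}

\section{Introduction}

Around 1960 Fuller \cite{F} studied the control problem
\begin{equation}\label{fuller}
\left\{
\begin{aligned}
&\int_0^\infty q^2(t)\,dt\to\min,\qquad q^{(m)}=u,\quad |u|\le 1,\\
&(q,q',\dots,q^{(m-1)})(0)=a\in\R^m,
\end{aligned}
\right.
\end{equation}
for $m=2$. He found that the optimal control brings the system to rest in finite time after infinitely many switchings, which accumulate in geometric progression. This behaviour is called chattering. By the work of Kupka \cite{Ku} and of Zelikin and Borisov \cite{ZB} it is a stable phenomenon in optimal control, and \eqref{fuller} is its basic model.

Problem \eqref{fuller} is invariant under a scaling group, so the optimal trajectories induce a flow on a sphere of dimension $m-1$. For $m=2$ this sphere is a single cycle. For $m=3$ there are one cycle and two rest points; see Grensted and Fuller \cite{GF}, Marchal \cite{Ma} and \cite{ZB}. For higher orders, Zelikin and Borisov \cite[Chapter 5]{ZB} studied self-similar trajectories and stated conjectures about this flow. One of them concerns the number of cycles, and they tested it numerically. To our knowledge, for general $m$ this number has not been determined and more complicated recurrent behaviour has not been excluded.

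The maximum principle reduces \eqref{fuller} to the case $n=2m$, $k=0$, $\sigma=(-1)^{m+1}$ of the Emden--Fowler equation
\begin{equation}\label{E}
y^{(n)}=\sigma|y|^k\sgn y,\qquad \sigma\in\{-1,1\}.
\end{equation}
This equation has a long history of its own \cite{KC}. Its oscillating solutions describe interfaces in higher order diffusion \cite{BM,Ga} and blow-up in fourth order models \cite{DLP,GP}. Brunovsk\'y and Mallet-Paret \cite{BMP} treated the case $n=4$, $\sigma=-1$, $0<k<1$. Astashova classified the solutions for $n=3,4$ in \cite{A16}, and constructed oscillating self-similar solutions of higher order in \cite{A14}. We know of no classification for $n\ge5$. For solutions of one sign the low order picture is known to break down: for every $n\ge12$ and suitable $k$ the blow-up profile is not unique \cite{AV,Ko}.

In this paper we show that for oscillating solutions the low order picture persists in every order. We find all the self-similar ones, and we prove that they describe every oscillating singularity of \eqref{E}. As a consequence we count the cycles of \eqref{fuller} and find their basins for all $m$. We also obtain the boundary behaviour of sign-changing large radial solutions of polyharmonic equations.

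Our starting point is the method used by Singh \cite{S} for the system $\Delta u=v^p$, $\Delta v=|\nabla u|^q$, which follows D\'iaz, Lazzo and Schmidt \cite{DLS}. There the solution is rescaled by the distance to the singular point. In logarithmic time this gives a three dimensional cooperative system, whose limit sets are found by Poincar\'e--Bendixson theory and by comparison with rescaled solutions. For oscillating solutions the order relation is of no use, and we replace it by a count of sign changes. This count is classical for linear equations \cite{El}. It is the discrete Lyapunov function of Mallet-Paret and Smith \cite{MPS}, whose argument we adapt in Lemma \ref{planar}. The sets $M_j$ below are analogues of the Morse sets in \cite{MP}, and the Borsuk--Ulam theorem is used much as in \cite{BF}. The main new point is that the translates and rescalings of one self-similar solution fill a surface which is a graph over the $(y,y')$-plane. Any other solution must touch one of them, and this forces uniqueness.

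\section{Main results}

Throughout, $n\ge3$, $k\ge0$, $k\ne1$, and
$$
f(y)=|y|^k\sgn y,\qquad \beta=\frac{n}{1-k},\qquad D_\lambda x=(\lambda^{\beta-i}x_i)_{0\le i\le n-1}.
$$
A solution of \eqref{E} is a function $y$ whose \emph{state} $\by=(y,y',\dots,y^{(n-1)})$ is locally absolutely continuous and which satisfies the equation almost everywhere. We always consider it on a maximal open interval $I_y$ on which $\by\neq0$. For $\lambda>0$ the function $\lambda^\beta y(t/\lambda)$ is again a solution, with state $D_\lambda\by(t/\lambda)$.

At a time when none of $y,y',\dots,y^{(n)}$ vanishes, the number $j$ of sign changes in this list is called the \emph{level} of $y$. It satisfies $(-1)^j=\sigma$, and it does not increase with time. Let
$$
J=\begin{cases}
\{j:\ (-1)^j=\sigma,\ 0<j<n/2\}&\mbox{ if }k>1,\\
\{j:\ (-1)^j=\sigma,\ n/2<j<n\}&\mbox{ if }k<1.
\end{cases}
$$

\begin{theorem}\label{thm1}
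For each $j\in J$ there are $L_j>0$ and a function $h_j$ with the following properties.
\begin{enumerate}
\item[(i)] $h_j(r+L_j)=-h_j(r)$. The zeros of $h_j$ are simple and form the set $L_j\Z$.
\item[(ii)] The solutions of \eqref{E} of constant level $j$ are exactly the functions
\begin{equation}\label{Y}
Y_{T,\phi}(t)=(T-t)^\beta h_j\big(\phi-\log(T-t)\big),\quad t<T,\qquad T,\phi\in\R.
\end{equation}
\end{enumerate}
\end{theorem}

We write $\mu_j=e^{-L_j}$, and $\Gamma_j$ for the closed curve $\{\bY_{0,\phi}(-1):\phi\in\R\}$. The next result says that the solutions \eqref{Y} describe all oscillating singularities. We state it for the more general system
\begin{equation}\label{sys}
\left\{
\begin{aligned}
x_i'&=c_i(t)x_{i+1}\qquad\mbox{ for }0\le i\le n-2,\\
x_{n-1}'&=\sigma c_{n-1}(t)f(x_0).
\end{aligned}
\right.
\end{equation}

\begin{theorem}\label{thm2}
Let $T<\infty$, and let $c_i$ be positive and continuous on $[t_0,T]$ with $c_i(T)=1$. If $n$ is even and $\sigma=(-1)^{n/2}$, assume that all $c_i\equiv1$. Let $x:[t_0,T)\to\R^n\setminus\{0\}$ solve \eqref{sys}, and suppose that, as $t\nearrow T$,
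$$
|x(t)|\to\infty\ \mbox{ if }k>1,\qquad x(t)\to0\ \mbox{ if }k<1.
$$
If $x_0$ has infinitely many zeros $t_1<t_2<\cdots$, then there is $j\in J$ such that:
\begin{enumerate}
\item[(i)] $\dist\big(D_{1/(T-t)}x(t),\Gamma_j\big)\to0$ as $t\nearrow T$.
\item[(ii)] $(T-t_{l+1})/(T-t_l)\to\mu_j$, and
$$
\limsup_{t\nearrow T}(T-t)^{-\beta}x_0(t)=-\liminf_{t\nearrow T}(T-t)^{-\beta}x_0(t)=\max h_j.
$$
\item[(iii)] If all $c_i\equiv1$, there is $\phi$ such that $D_{1/(T-t)}\big(x(t)-\bY_{T,\phi}(t)\big)\to0$. In particular $T-t_l\sim C\mu_j^{\,l}$ for some $C>0$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor1}
Every solution of \eqref{E} of the form $(T-t)^\beta h(\log(T-t))$, with $h$ periodic and sign-changing, is one of the functions \eqref{Y}.
\end{cor}

Taking $n=2m$, $k=p$ and $\sigma=(-1)^{m+1}$ we obtain a result on boundary blow-up.

\begin{cor}\label{cor2}
Let $m\ge2$, $p>1$, and let $U$ be an unbounded radial solution of
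$$
(-\Delta)^mU+|U|^{p-1}U=0\quad\mbox{ in }B_R\subset\R^N
$$
with infinitely many nodal radii $r_1<r_2<\cdots$. Then, for one of the $\lfloor m/2\rfloor$ indices $j\in J$,
$$
\frac{R-r_{l+1}}{R-r_l}\to\mu_j\quad\mbox{ and }\quad \limsup_{r\nearrow R}(R-r)^{\frac{2m}{p-1}}|U(r)|=\max h_j.
$$
\end{cor}

We turn to the Fuller problem. Here $n=2m$, $k=0$, $\sigma=(-1)^{m+1}$, and $J$ consists of the $\lfloor m/2\rfloor$ numbers $m+1,m+3,\dots$ that are less than $2m$. The scaling acts on $\R^m$ by $a_i\mapsto\lambda^{m-i}a_i$, $0\le i\le m-1$.

\begin{theorem}\label{thm3}
Let $m\ge2$. For every $a\neq0$, problem \eqref{fuller} has a unique optimal trajectory, which reaches the origin at a finite time $T$. There are sets
$$
\R^m=E_{m+1}\supset E_{m+3}\supset E_{m+5}\supset\cdots,\qquad E_j=\{0\}\ \mbox{ for }j>2m,
$$
invariant under the scaling and under the optimal motion, such that:
\begin{enumerate}
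\item[(i)] For $j\le2m$, $E_j$ is the graph of a continuous map $\R^{2m-j+1}\to\R^{j-m-1}$.
\item[(ii)] If $j\in J$ and $a\in E_j\setminus E_{j+2}$, the optimal control takes the values $\pm1$ on $[0,T)$ and has infinitely many switching times $t_l$, with $T-t_l\sim C\mu_j^{\,l}$.
\item[(iii)] If $m$ is odd and $a\in E_{2m}\setminus\{0\}$, the optimal control is constant on $[0,T)$.
\item[(iv)] The flow induced on the sphere of scaling orbits has exactly $\lfloor m/2\rfloor$ cycles, one for each $j\in J$, and each has two switchings per period. The cycle with index $j$ attracts exactly the points of $E_j\setminus E_{j+2}$. There are two rest points if $m$ is odd and none if $m$ is even.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) Existence, uniqueness and finite arrival time in Theorem \ref{thm3} are not new, but they come out of the proof. By part (i), the cycle with index $m+1$ attracts an open set of full measure.

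(ii) For $k=0$ the number $\mu_j$ is algebraic. Take $T=0$ and zeros at $-\mu^i$. By Taylor's formula at $t=0$, the condition $y(-1)=0$ reads $\sum_{i\ge0}(-1)^i[(1-\mu^{i+1})^n-(1-\mu^i)^n]=0$, that is,
$$
\sum_{l=1}^n(-1)^l\binom nl\frac{1-\mu^l}{1+\mu^l}=0.
$$
For $n=4$ this gives Fuller's ratio $0.2421\ldots$

(iii) The change $t\mapsto-t$ replaces $\sigma$ by $(-1)^n\sigma$ and the level $j$ by $n-j$. Thus Theorem \ref{thm1} covers all levels except $0$, $n$ and $n/2$. The first two belong to solutions of one sign. The third does not occur at a singularity of \eqref{E}, as we shall see, and we do not classify it.
\end{remark}

Section 3 collects the facts about sign changes that we need. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections 4, 5 and 6.

\section{A detour in cyclic systems}

The numbers $\beta-i$, $0\le i\le n-1$, are nonzero and have the sign of $1-k$. Put
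$$
\delta_\lambda x=(\lambda^{|\beta-i|}x_i)_i,\qquad \rho(x)=\sum_i|x_i|^{1/|\beta-i|},\qquad
\tau(x)=\begin{cases}\rho(x)&\mbox{ if }k<1,\\ 1/\rho(x)&\mbox{ if }k>1.\end{cases}
$$
Then $\rho(\delta_\lambda x)=\lambda\rho(x)$ and $\tau(D_\lambda x)=\lambda\tau(x)$. Let $S=\{\rho=1\}$ and $\hat x=D_{1/\tau(x)}x\in S$.

\begin{lemma}\label{cauchy}
For each $x\ne0$ there is a unique solution of \eqref{E} with $\by(0)=x$. Let $x^\nu$ be solutions of systems \eqref{sys}, not continuable in $\R^n\setminus\{0\}$, whose coefficients tend to $1$ locally uniformly. If $x^\nu(0)\to x$, then $x^\nu\to\by$ locally uniformly on $I_y$.
\end{lemma}
\begin{proof}
Let $x_l$ be the first nonzero component of $x$. Any solution satisfies $y\sim x_lt^l/l!$ as $t\to0$. So zeros of $y$ are isolated, and the sign of $y$ on each side of $0$ is determined by $x$. Existence follows from Peano's theorem if $k>0$ and by direct integration if $k=0$. For two solutions $y,z$ and small $t\neq0$,
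$$
|f(y)-f(z)|(t)\le C|t|^{l(k-1)}|y-z|(t)\le C|t|^{n+l(k-1)}\sup_{|t'|\le|t|}|f(y)-f(z)|(t').
$$
The exponent is positive, so $y=z$ near $0$. The last assertion follows from uniqueness and the Arzel\`a--Ascoli theorem. Indeed, the first component of a limit with nonzero state has isolated zeros, so $f(x_0^\nu)$ converges almost everywhere.
\end{proof}

By compactness there is $t_*>0$ such that solutions starting on $S$ exist for $|t|\le t_*$ and satisfy $1/2\le\tau(\by)\le2$ there. By scaling, $\tau(\by(t))\to0$ at any finite endpoint of $I_y$, and the time
$$
s=\int\frac{dt}{\tau(\by(t))}
$$
runs over all of $\R$. In this time $\hat\by$ defines a continuous flow $\varphi_s$ on $S$, which commutes with $x\mapsto-x$. The variation of $\log\rho(\by)$ over $s$-intervals of a given length is uniformly bounded.

We extend the components of $x\in\R^n$ by $x_{i+n}=\sigma x_i$. If no component vanishes, let $\cN(x)$ be the number of $i\in\{0,\dots,n-1\}$ with $x_ix_{i+1}<0$. For any $x\ne0$, let $\cN^-(x)$ and $\cN^+(x)$ be the least and the greatest value of $\cN$ obtained by replacing the zero components with nonzero numbers. We call $x$ \emph{regular} if these agree. The regular points with value $j$ form an open set $\cO_j$, invariant under $x\mapsto-x$ and under $D_\lambda$. The following facts are immediate.
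\begin{enumerate}
\item[(P1)] $\cN^-$ is lower and $\cN^+$ is upper semicontinuous, and $(-1)^{\cN^\pm}=\sigma$.
\item[(P2)] $x$ is regular if and only if $x_i=0$ implies $x_{i-1}x_{i+1}<0$. In particular $(x_i,x_{i+1})\ne0$ at regular points, and no component vanishes in $\cO_0\cup\cO_n$.
\item[(P3)] If $d$ consecutive components of $x\neq0$ vanish, then $\cN^-(x)\le n-d$ and $\cN^+(x)\ge d$. If $n$ is even and every second component vanishes, then $\cN^+(x)\ge n/2$.
\item[(P4)] If $Q\subset\cO_j$ is compact, there is $K$ such that $x+x'\in\cO_j$ whenever $\hat x\in Q$ and $\rho(x)\ge K\rho(x')$.
\end{enumerate}

A \emph{chain} is a locally absolutely continuous function $w$ from an interval to $\R^n\setminus\{0\}$ such that $w_i'=g_iw_{i+1}$ almost everywhere, for all $i$, with some functions $g_i\ge0$.

\begin{lemma}\label{chain}
Along a chain, $\cN^-$ and $\cN^+$ are nonincreasing. In particular, a chain that lies in $\cO_j$ at two times lies in $\cO_j$ between them.
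\end{lemma}
\begin{proof}
Fix $t_0$. Just after $t_0$ the nonzero components keep their signs. By induction along each block of zeros, a component that vanishes at $t_0$ is then zero or has the sign of the next component that is nonzero at $t_0$. Hence $\cN^-(w(t))\le\cN^-(w(t_0))$ just after $t_0$. Just before $t_0$ the reverse inequality holds by (P1). So $\cN^-$ is nonincreasing. The function $((-1)^iw_i(-t))_i$ is a chain for the sign $(-1)^n\sigma$, and its $\cN^-$ equals $n-\cN^+(w(-t))$. This gives the claim for $\cN^+$.
\end{proof}

\begin{lemma}\label{reg}
(i) A solution of \eqref{sys} in $\R^n\setminus\{0\}$ is a chain, and it is regular at a dense set of times.

(ii) If $y\ne z$ solve \eqref{E}, then $\by-\bz$ is a chain on $I_y\cap I_z$. It is regular at some time in every open subinterval if $k>0$. If $k=0$, this holds for every open subinterval in which $y$ changes sign at least $n$ times.
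\end{lemma}
\begin{proof}
(i) The zeros of $x_0$ are isolated, as in Lemma \ref{cauchy}. Between them $x_{n-1}$ is strictly monotone, so by Rolle's theorem every component has finitely many zeros there.

(ii) By uniqueness $\by-\bz$ does not vanish, and it is a chain because $f$ is nondecreasing. If $f(y)-f(z)$ has a strict sign on some interval, we conclude as in (i). For $k>0$ such intervals are dense. If $k=0$ and there is none, then $y-z$ is a nonzero polynomial of degree less than $n$ which vanishes at every sign change of $y$.
\end{proof}

Thus near the right end of its interval every solution stays in one set $\cO_j$. We call this $j$ its \emph{terminal level}. Let $C_j$ be the set of states of the solutions of \eqref{E} that stay in $\cO_j$ on all of $I_y$, and let $M_j=C_j\cap S$. By Lemmas \ref{chain} and \ref{reg}, these are the solutions of constant level $j$.

\begin{lemma}\label{morse}
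Let $(-1)^j=\sigma$.
\begin{enumerate}
\item[(i)] $M_j$ is compact. If $y$ has terminal level $j$, then $\dist(\hat\by,M_j)\to0$ as $s\to\infty$.
\item[(ii)] If $0<j<n$, then $M_j\neq\emptyset$.
\item[(iii)] If $0<j<n$, a solution of terminal level $j$ changes sign infinitely often as $s\to\infty$. A solution in $C_j$ does so also as $s\to-\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose that $x^\nu\to x$ in $S$ and $\varphi_s(x^\nu)\in\cO_j$ for $|s|<s_\nu\to\infty$. Whenever $\varphi_s(x)$ is regular, it lies in $\cO_j$. Such times are dense, so $x\in M_j$ by Lemma \ref{chain}. Both claims follow.

(ii) The unit vectors with $x_i=0$ for $j<i<n$ form a $j$-dimensional sphere, on which $\cN^-\le j$ by (P3) and (P1). By the Borsuk--Ulam theorem, for each $\nu$ it contains a point $x$ such that the first $j-1$ components of $\varphi_{2\nu}(\hat x)$ vanish. There $\cN^+\ge j$, again by (P3) and (P1). Hence $\varphi_s(\hat x)\in\cO_j$ for $0<s<2\nu$. A limit point of $\varphi_\nu(\hat x)$ lies in $M_j$.

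(iii) In $\cO_j$ every zero of a component of $\by$ is a sign change. Suppose that $y$ has no zeros for large $s$. By Rolle's theorem the same holds for all components. Then the $\omega$-limit set of $\hat\by$ is an invariant subset of $M_j$ contained in a closed orthant, and hence in the open orthant. So for large $s$ we have $|y^{(i)}|\asymp\rho(\by)^{|\beta-i|}$ for all $i<n$, and
$$
\frac{d}{ds}\log|y^{(i)}|=\tau(\by)\,\frac{y^{(i+1)}}{y^{(i)}}
$$
is bounded away from zero. As $0<j<n$, both signs occur. Thus one component tends to infinity and another to zero, which is a contradiction. For $s\to-\infty$ we reverse time.
\end{proof}

\begin{lemma}\label{forward}
Let $y\neq z$ be solutions of \eqref{E} with finite right endpoints $T_y,T_z$ and with terminal levels at least $j$. Then $\cN^-(\by-\bz)\ge j$ on $I_y\cap I_z$.
\end{lemma}
\begin{proof}
Let $T_y<T_z$ and $t\nearrow T_y$. If $k>1$, then $\rho(\by)\to\infty$ while $\bz$ stays bounded, and we use Lemma \ref{morse}(i) and (P4). If $k<1$, then $\by-\bz\to-\bz(T_y)$, and we use (P1). In both cases $\cN^-\ge j$ near $T_y$, and hence at all earlier times.

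Let $T_y=T_z=T$. Then $\by-\bz$ is regular at times arbitrarily close to $T$. This is Lemma \ref{reg}(ii), unless $k=0$ and both solutions have a constant sign near $T$. In that case they equal $\pm(T-t)^n/n!$ near $T$, so $\by-\bz=2\by$ there. At a regular time the value of $\cN^-(\by-\bz)$ does not change if $y$ is slightly translated. By the first case it is at least $j$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

If $y$ solves \eqref{E} on $(-\infty,T)$, we set
\begin{equation}\label{resc}
\xi(r)=D_{1/(T-t)}\by(t),\qquad r=-\log(T-t).
\end{equation}
Since $k\beta=\beta-n$, this function solves the autonomous system
\begin{equation}\label{aut}
\left\{
\begin{aligned}
\xi_i'&=b_i\xi_i+\xi_{i+1}\qquad\mbox{ for }0\le i\le n-2,\\
\xi_{n-1}'&=b_{n-1}\xi_{n-1}+\sigma f(\xi_0),
\end{aligned}
\right.
\end{equation}
with $b_i=\beta-i$. With $b_i=0$, system \eqref{aut} is \eqref{E} itself. The next two lemmas apply to both choices. As \eqref{resc} preserves signs, Lemmas \ref{chain} and \ref{reg} apply to solutions of \eqref{aut} and to their differences. A function on $\R$ is called \emph{recurrent} if its value at $0$ is a limit of its values both as $r\to\infty$ and as $r\to-\infty$.

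\begin{lemma}\label{recur}
Let $\xi\ne\tilde\xi$ solve \eqref{aut} on $\R$, with values in $\R^n\setminus\{0\}$, and let $\xi_0$ change sign infinitely often. If the pair $(\xi,\tilde\xi)$ is recurrent, then $\xi-\tilde\xi$ is regular at all times.
\end{lemma}
\begin{proof}
By Lemma \ref{reg}(ii), $\xi-\tilde\xi$ lies in some $\cO_{j'}$ at some time. By recurrence and continuous dependence it returns to $\cO_{j'}$ at arbitrarily large positive and negative times. Now use Lemma \ref{chain}.
\end{proof}

\begin{lemma}\label{planar}
Let $0<j<n$, and let $\Lambda\subset C_j$ be a minimal compact invariant set of \eqref{aut}. Then $\Lambda$ is the orbit of a solution $\xi$ such that, for some $L>0$, $\xi(r+L)=-\xi(r)$ and the zeros of $\xi_0$ form the set $L\Z$.
\end{lemma}
\begin{proof}
A solution $\xi$ in $\Lambda$ is recurrent, and so are the pairs $(\xi(\cdot+r'),\pm\xi(\cdot+r''))$. Write $\pi_0x=(x_0,x_1)$. By Lemma \ref{recur} and (P2),
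\begin{equation}\label{inj}
\pi_0\xi(r')=\pm\pi_0\xi(r'')\quad\Longrightarrow\quad\xi(\cdot+r')=\pm\xi(\cdot+r'').
\end{equation}
The zeros $r_l$, $l\in\Z$, of $\xi_0$ are simple. Put $A_l=|\xi_1(r_l)|$. With a suitable choice of sign, $\gamma_l=\pm\pi_0\xi([r_l,r_{l+1}])$ is a path in the half-plane $x_0\ge0$ from $(0,A_l)$ to $(0,-A_{l+1})$.

Suppose that $\gamma_l\cap\gamma_{l+1}=\emptyset$ for all $l$. The endpoints of disjoint paths in a half-plane cannot interlace, so $A_{l+1}-A_l$ and $A_{l+2}-A_{l+1}$ have the same strict sign. Thus $(A_l)$ is strictly monotone. But recurrence gives $A_{l_\nu}\to A_0$ for some $l_\nu\to\infty$, which is a contradiction.

So some $\gamma_l$ meets $\gamma_{l+1}$. By \eqref{inj}, there is a shift $L$ which changes the sign of $\xi$ and maps $(r_l,r_{l+1})$ onto $(r_{l+1},r_{l+2})$. The claim follows after a translation of $r$.
\end{proof}

\begin{lemma}\label{growth}
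If $0<j<n/2$, there is $s_0>0$ such that along every solution in $C_j$ the size $\rho(\by)$ at least doubles over each $s$-interval of length $s_0$. If $n/2<j<n$, it is at least halved.
\end{lemma}
\begin{proof}
By time reversal we may assume that $j<n/2$. We first show that, for some $K$,
\begin{equation}\label{almost}
\rho(\by(t_1))\le K\rho(\by(t_2))\quad\mbox{ for all solutions in $C_j$ and all }t_1<t_2.
\end{equation}
Put $\tilde y(t)=y(t_1+t_2-t)$ and $w_\pm=y\pm\tilde y$. At the midpoint of $[t_1,t_2]$ the odd derivatives of $w_+$ and the even derivatives of $w_-$ vanish. Suppose that $\rho(\by(t_1))/\rho(\by(t_2))$ is very large.

If $n$ is even, then $\tilde y$ solves \eqref{E}, and $\bw_-(t_1)\in\cO_j$ by (P4). So $\bw_-$ is a chain, and (P3) at the midpoint gives $j\ge n/2$.

If $n$ is odd, then $w_+^{(n)}=\sigma(f(y)-f(\tilde y))$ and $\sigma w_-^{(n)}=f(y)-f(-\tilde y)$. So $(\bw_+,\sigma\bw_-)$ is a chain in $\R^{2n}$ for the sign $+1$. The points $(x,\sigma x)$ with $x\in M_j$ form a compact set of regular points of value $2j$. As in (P4), the chain is regular with value $2j$ at $t_1$. At the midpoint every second component vanishes, so $2j\ge n$.

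Both cases contradict $j<n/2$, which proves \eqref{almost}.

If there were no $s_0$ as claimed, \eqref{almost} would give solutions in $C_j$ with $1/K\le\rho\le2K$ on arbitrarily long $s$-intervals. A limit of these is a solution on $\R$ with compact orbit closure in $C_j$. By Lemma \ref{planar} with $b_i=0$, there is then a periodic solution $y$ in $C_j$ with $y(0)=0$. For odd $n$ this is impossible, since $\int yy^{(n)}=0$ over a period. For even $n$, the function $-y(-t)$ is a solution with the same period and the same values of $y,y'$ at $0$. By Lemma \ref{recur} and (P2) it equals $y$. Its level is $n-j$, so $j=n/2$, a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm1}.} Fix $j\in J$. The argument has five steps.

\medskip
\noindent{\it Step 1: The rescaled flow.}

By Lemma \ref{growth}, $\tau(\by)$ is at least halved over each $s$-interval of length $s_0$. So every solution in $C_j$ is defined on a half-line $(-\infty,T)$ with $T<\infty$. The remaining time
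$$
\theta(x)=\int_0^\infty\tau(\by)\,ds,\qquad \by|_{s=0}=x,
$$
is positive and continuous on $C_j$, and $\theta(D_\lambda x)=\lambda\theta(x)$. Hence $\mathcal K=\{x\in C_j:\theta(x)=1\}$ is nonempty and compact. It is invariant under \eqref{aut}, where from now on $b_i=\beta-i$.

By Lemma \ref{planar}, $\mathcal K$ contains a closed orbit $\Gamma=-\Gamma$, described by a solution $\xi$ of minimal period $2L$. Set $h_j=\xi_0$ and $L_j=L$, and define $Y_{T,\phi}$ by \eqref{Y}. Then part (i) holds, and these solutions have constant level $j$. It remains to prove that $\mathcal K=\Gamma$. Let
$$
\Sigma=\{0\}\cup\{D_\lambda x:\ x\in\Gamma,\ \lambda>0\}.
$$
For any given $t$, each point of $\Sigma\setminus\{0\}$ is the state at time $t$ of some $Y_{T,\phi}$.

By Lemma \ref{recur}, $x-x'$ is regular for distinct $x,x'\in\Gamma$. The set of such pairs is connected and contains the pairs $(x,-x)$. Therefore
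\begin{equation}\label{GG}
x-x'\in\cO_j\quad\mbox{ for all distinct }x,x'\in\Gamma.
\end{equation}

\noindent{\it Step 2: Let $\zeta$ be a solution of \eqref{aut} in $\mathcal K$. Suppose that there are $r_\nu\to-\infty$ such that, for each $\phi$ in a dense set, $\zeta(r_\nu)-\xi(r_\nu+\phi)$ lies in a compact subset of $\cO_j$ for large $\nu$. Then}
\begin{equation}\label{back}
\zeta(r)-x\in\cO_j\cup\{0\}\quad\mbox{ for all }r\in\R,\ x\in\Sigma.
\end{equation}

Let $z$ be the solution of \eqref{E} on $(-\infty,0)$ that corresponds to $\zeta$. By scaling, it suffices to show that $\bz(t)-\bY_{T,\phi}(t)\in\cO_j$ whenever $Y_{T,\phi}\ne z$ and $t<\min\{T,0\}$. Lemma \ref{forward} gives $\cN^-\ge j$.

For the bound $\cN^+\le j$, put $t_\nu=-e^{-r_\nu}\to-\infty$. Then
$$
D_{1/|t_\nu|}\big(\bz(t_\nu)-\bY_{T,\phi}(t_\nu)\big)=\zeta(r_\nu)-\xi(r_\nu+\phi)+o(1).
$$
If $\phi$ is in the dense set, this lies in $\cO_j$ for large $\nu$, so $\cN^+\le j$ at all times. For general $\phi$, Lemma \ref{reg}(ii) gives a time $t'<t$ at which the difference is regular. A small change of $\phi$ does not alter $\cN^+$ at $t'$. So $\cN^+\le j$ at $t'$, and hence at $t$.

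\medskip
\noindent{\it Step 3: The surface $\Sigma$ is a graph.}

By \eqref{GG}, Step 2 applies to every solution in $\Gamma$. After scaling we get
\begin{equation}\label{SS}
x-x'\in\cO_j\quad\mbox{ for all distinct }x,x'\in\Sigma.
\end{equation}
By (P2), each map $\pi_ix=(x_i,x_{i+1})$ is injective on $\Sigma$. The set $\pi_i\Gamma$ is compact, connected and symmetric, and it avoids the origin. So it meets every orbit of the dilations in the plane. It follows that $\pi_i:\Sigma\to\R^2$ is onto and proper, hence a homeomorphism.

For $v\in\R^n$, let $p_i(v)$ be the point of $\Sigma$ with $\pi_ip_i(v)=\pi_iv$. Let $P(v)$ be the set of $x\in\Sigma$ for which $x-v$ is zero or not regular. We claim that $P(v)$ is connected and contains $p_0(v)$. By (P2), it is the union over $i$ of the sets
$$
P_i=\{x\in\Sigma:\ x_i=v_i,\ (x_{i-1}-v_{i-1})(x_{i+1}-v_{i+1})\ge0\}.
$$
The curve $\{x\in\Sigma:x_i=v_i\}$ is parametrised by $x_{i+1}\in\R$. Along it $x_{i-1}$ is strictly decreasing, by \eqref{SS} and (P2). So $P_i$ is the arc of this curve between $p_{i-1}(v)$ and $p_i(v)$. Consecutive arcs share an endpoint, which proves the claim.

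\medskip
\noindent{\it Step 4: $\Gamma$ is the only minimal set in $\mathcal K$.}

Let $\tilde\Gamma$ be another one. By Lemma \ref{planar} it is a closed orbit, and Steps 1--3 apply to it as well. Any pair of periodic solutions is recurrent. So by Lemma \ref{recur} all points of the connected set $\Gamma-\tilde\Gamma$ are regular, and they lie in a single $\cO_{j'}$.

Take $v\in\tilde\Gamma$ and write $p_0(v)=\delta_\lambda x$ with $x\in\Gamma$. Since $x-v$ is regular, $\lambda\ne1$. Exchanging the two orbits if necessary, we may assume that $\lambda<1$. The connected set $P(v)$ does not meet $\Gamma$ and contains $\delta_\lambda x$. Hence it does not meet the connected set
$$
\Sigma^+=\{\delta_{\lambda'}x':\ x'\in\Gamma,\ \lambda'\ge1\}.
$$
So all points of $\Sigma^+-v$ are regular and have the same value of $\cN^\pm$. By (P4) for large $\lambda'$, this value is $j$. Thus $j'=j$.

Now Step 2 applies to the solutions in $\tilde\Gamma$, and gives $v-p_0(v)\in\cO_j\cup\{0\}$. The first two components of this vector vanish, so $v=\delta_\lambda x$. This contradicts $\theta(v)=\theta(x)=1$.

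\medskip
\noindent{\it Step 5: $\mathcal K=\Gamma$.}

Let $\zeta$ be any solution in $\mathcal K$. Its $\alpha$-limit set contains a minimal set, and therefore contains $\Gamma$. So there are $r_\nu\to-\infty$ and $\phi_*$ such that $\zeta(r_\nu)-\xi(r_\nu+\phi_*)\to0$. By \eqref{GG}, the hypothesis of Step 2 holds for all $\phi\notin\phi_*+2L\Z$. Taking $x=p_0(\zeta(r))$ in \eqref{back}, we obtain $\zeta(r)\in\Sigma\cap\mathcal K=\Gamma$. \qed

\section{Proof of Theorem \ref{thm2}}

Write $\tau(t)=\tau(x(t))$, so that $\tau(t)\to0$ as $t\nearrow T$. Let $j$ be the terminal level of $x$. Since $x_0$ has infinitely many zeros, (P2) gives $0<j<n$.

\medskip
\noindent{\it Step 1: Limits of rescaled solutions.}

Let $t^\nu\nearrow T$, and put
$$
x^\nu(t)=D_{1/\tau(t^\nu)}\,x\big(t^\nu+\tau(t^\nu)t\big).
$$
Extend each $c_i$ by constants outside $[t_0,T]$. Then $x^\nu$ solves a system \eqref{sys} whose coefficients tend to $1$ locally uniformly. It cannot be continued to the right, and the left end of its interval tends to $-\infty$. Along a subsequence $x^\nu(0)$ converges in $S$. By Lemma \ref{cauchy}, $x^\nu\to\by$ locally uniformly on $I_y$, for a solution $y$ of \eqref{E}. At each time when $\by$ is regular it lies in $\cO_j$. Hence $\by(0)\in M_j$.

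\medskip
\noindent{\it Step 2: $j\in J$.}

Suppose that $j=n/2$. By assumption $x=\bz$ for a solution $z$ of \eqref{E}. Choose a zero $t'$ of $z'$ so close to $T$ that $\bz\in\cO_j$ on $[2t'-T,T)$. The function $z(2t'-t)$ is also a solution, of level $n-j=j$. Put $w(t)=z(t)-z(2t'-t)$. As in the first part of the proof of Lemma \ref{forward}, $\bw\in\cO_j$ near $T$. Since $w$ is odd about $t'$, the same holds near $2t'-T$. By Lemma \ref{chain}, $\bw(t')\in\cO_j$. This contradicts $w(t')=w'(t')=0$.

Suppose that $j\ne n/2$ and $j\notin J$. We apply Theorem \ref{thm1} with time reversed. It gives $t^*>0$ such that all solutions starting on $M_j$ exist up to time $t^*$ and have $\tau(\by(t^*))\ge3$. By Step 1, for all $t$ near $T$ the time $t'=t+t^*\tau(t)$ satisfies $t'<T$ and $\tau(t')\ge2\tau(t)$. Iterating, we contradict $T<\infty$.

\medskip
\noindent{\it Step 3: Proof of (i) and (ii).}

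Every solution starting on $M_j$ reaches $\tau\le1/3$ before the time $C=\max_{M_j}\theta$. By Step 1, for every $t$ near $T$ there is $t'\in(t,T)$ with $t'\le t+C\tau(t)$ and $\tau(t')\le\tau(t)/2$. Iterating, we obtain times at which $\tau$ tends to zero, and these must converge to $T$. Hence $T-t\le2C\tau(t)$ near $T$.

In the setting of Step 1, let $T^\nu=(T-t^\nu)/\tau(t^\nu)$ and $\theta=\theta(\by(0))$. For each fixed $t<\theta$ and large $\nu$ we have
$$
t<T^\nu\le t+2C\tau(x^\nu(t)).
$$
Letting $\nu\to\infty$ and then $t\nearrow\theta$, we find $T^\nu\to\theta$. Therefore, along a subsequence,
$$
D_{1/(T-t^\nu)}\,x\big(T+(T-t^\nu)t\big)\to\bY_{0,\phi}(t)\quad\mbox{ locally uniformly in }t<0,
$$
for some $\phi$. This proves (i) and the second claim in (ii). The first components converge in $C^1$, and $Y_{0,\phi}$ has simple zeros. Taking $t^\nu$ among the zeros $t_l$ gives the first claim in (ii).

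\medskip
\noindent{\it Step 4: Proof of (iii).}

Let $T=0$ and $x=\bz$, and keep the notation of Section 4. Define
$$
\Phi:\Sigma\setminus\{0\}\to\R/2L\Z,\qquad \Phi(D_\lambda\xi(r))=r+\log\lambda.
$$
This map is continuous, and it equals $\phi$ along $\bY_{T',\phi}$ for every $T'$. Put $\phi(t)=\Phi(p_0(\bz(t)))$ for $t$ near $0$. The map $p_0$ is continuous, commutes with $D_\lambda$ and fixes $\Sigma$. So (i) gives
$$
D_{1/|t|}\bz(t)-\xi(\phi(t)-\log|t|)\to0,
$$
and it suffices to show that $\phi(t)$ converges.

Fix $\eta>0$. Consider the pairs $(v,x)\in\Gamma\times\Sigma$ such that $x=0$ or $\dist(\Phi(x),\Phi(v))\ge\eta/2$. They form a closed set, on which $v-x\in\cO_j$ by \eqref{SS}. This inclusion survives a uniformly small perturbation of $v$, by compactness for bounded $x$ and by (P4) for large $x$. Hence, for $t'$ close enough to $0$,
$$
\bz(t')-x\in\cO_j\quad\mbox{ for all $x\in\Sigma\setminus\{0\}$ with }\dist(\Phi(x),\phi(t'))\ge\eta.
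$$
Let $t\in(t',0)$, and let $Y$ be the solution with $\bY(t)=p_0(\bz(t))$. Suppose that $\dist(\phi(t),\phi(t'))\ge\eta$. Then $\bz-\bY\in\cO_j$ at time $t'$. By Lemmas \ref{chain} and \ref{forward}, the same holds at time $t$. But there the first two components vanish. This contradiction shows that $\phi(t)$ satisfies the Cauchy criterion. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor1}.} The rescaled state is periodic, so the level is constant. It belongs to $J$ by Step 2 above, and Theorem \ref{thm1} applies. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor2}.} For $0\le i<m$ put
$$
x_{2i}=\Delta^iU,\qquad x_{2i+1}=(r/R)^{N-1}(\Delta^iU)'.
$$
These solve \eqref{sys} near $r=R$, with $c_{2i}=(R/r)^{N-1}$, $c_{2i+1}=(r/R)^{N-1}$ and $\sigma=(-1)^{m+1}$. By uniqueness $x\neq0$. Moreover $|x|\to\infty$, since otherwise $U$ would extend beyond $R$. Now apply Theorem \ref{thm2}. \qed

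\section{Proof of Theorem \ref{thm3}}

Let $n=2m$, $k=0$ and $\sigma=(-1)^{m+1}$. For $m<j\le 2m$ with $(-1)^j=\sigma$, let $W_j$ consist of $0$ and of the states of all solutions of \eqref{E} with terminal level at least $j$. This set is invariant under \eqref{E}, under $D_\lambda$ and under $x\mapsto-x$. It is closed, because a limit solution has level at least $j$ at all its regular times.

\medskip
\noindent{\it Step 1: Solutions in $W_{m+1}$ reach the zero state in finite time.}

Suppose that the terminal level lies in $J$. By Lemmas \ref{morse}(i) and \ref{growth}, for large $s$ the quantity $\tau(\by)$ is multiplied by at most $3/4$ over each $s$-interval of length $s_0$. So $T<\infty$.

If the terminal level is $2m$, then $m$ is odd and the level is $2m$ at all times. No component vanishes, and $|y^{(n-1)}|$ decreases with unit speed. So $T<\infty$, and $y=\pm(T-t)^n/n!$ on $I_y$.

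\medskip
\noindent{\it Step 2: With $d=2m-j+1$, the map $\Pi_jx=(x_m,\dots,x_{m+d-1})$ is a homeomorphism from $W_j$ onto $\R^d$.}

If $x,x'\in W_j$ are distinct, then $\cN^-(x-x')\ge j$. This is clear if one of them is $0$, and otherwise it is Lemma \ref{forward}. If $\Pi_jx=\Pi_jx'$, then (P3) gives $\cN^-(x-x')\le j-1$. So $\Pi_j$ is injective. It does not vanish on the compact set $W_j\cap S$, so by homogeneity it is proper.

To see that it is onto, fix $a\in\R^d\setminus\{0\}$. For a unit vector $(\vartheta,b)\in\R\times\R^{j-1}$, let $X(\vartheta,b)\neq0$ be the state with $\Pi_jX=(\sgn\vartheta)\,\delta_{|\vartheta|}a$ whose remaining $j-1$ components are $b$. Here $\delta_\lambda$ acts with the weights of $x_m,\dots,x_{m+d-1}$, and $\delta_0=0$. The map $X$ is odd and continuous.

By the Borsuk--Ulam theorem, for each $\nu$ there is $(\vartheta_\nu,b_\nu)$ such that the first $j-1$ components of $\varphi_\nu(\hat X(\vartheta_\nu,b_\nu))$ vanish. By (P3) and (P1), $\cN^+\ge j$ along this orbit for $s\le\nu$. So a limit point $(\vartheta,b)$ satisfies $X(\vartheta,b)\in W_j$. Injectivity gives $\vartheta\neq0$. After a dilation and possibly a change of sign, we obtain a point of $W_j$ with $\Pi_jx=a$.

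\medskip
\noindent{\it Step 3: Optimality.}

Given $a\ne0$, let $y$ be the solution with $\by(0)\in W_{m+1}$ and $\Pi_{m+1}\by(0)=a$, extended by zero after its endpoint $T$. Then $q=y^{(m)}$ is admissible in \eqref{fuller}, with control $u=\sigma\sgn y$. Let $\tilde q$ be any admissible trajectory, with control $\tilde u$. We integrate by parts $m$ times. The boundary terms vanish, because $\tilde q$ and $q$ have the same initial data and $\by(T)=0$. Thus
$$
\int_0^\infty q(\tilde q-q)\,dt=(-1)^m\int_0^Ty(\tilde u-u)\,dt=\int_0^T\big(|y|-\sigma y\tilde u\big)\,dt\ge0.
$$
Hence $\int\tilde q^2\ge\int q^2+\int(\tilde q-q)^2$, and $q$ is the unique optimal trajectory.

\medskip
\noindent{\it Step 4: Conclusion.}

Put $E_j=\Pi_{m+1}(W_j)$ for $j\le2m$. Part (i) follows from Step 2, and part (iii) from Step 1.

If $j\in J$ and $a\in E_j\setminus E_{j+2}$, then $y$ has terminal level $j$. By Lemma \ref{morse}(iii) it has infinitely many zeros, and near $T$ these are exactly the switching times. The index in Theorem \ref{thm2} is the terminal level, so part (iii) of that theorem gives (ii).

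Finally, by Steps 2 and 3, $\Pi_{m+1}$ identifies the flow on the sphere of scaling orbits with the flow $\varphi_s$ on $W_{m+1}\cap S$. The level is constant along a cycle or at a rest point, so each of these lies in some $M_j$ with $j>m$. For $j\in J$, Theorem \ref{thm1} shows that $M_j$ is a single cycle with two zeros of $y$ per period. The set $M_{2m}$ occurs only for odd $m$, and by Step 1 it consists of two rest points. The description of the basins follows from Lemma \ref{morse}(i). This proves (iv). \qed

\end{document}
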